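\documentclass{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}

\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbf A}
\newcommand{\bc}{\mathbf c}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
\textbf{\large Ivrii's conjecture and the two-term Weyl law fail\\ in a constant magnetic field}

\medskip
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Ivrii's conjecture asserts that the periodic trajectories of a smooth Euclidean billiard have measure zero. We show that its analogue for a charged particle in a constant magnetic field is false, even in domains too narrow to contain a Larmor circle. For each even $k\geq4$ we construct such a smooth planar domain with an open set of $k$-periodic trajectories. For $k=4$ one hole suffices.

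In the latter domain the Dirichlet operator $(-ih\nabla-\A)^2$ has at least $c/h$ eigenvalues within $O(h^\infty)$ of each Landau level in a fixed energy interval, and also of each midpoint between these levels. As a result, the counting function has no two-term asymptotics at any energy in this interval, with at most countably many exceptions.
\end{abstract}

\tableofcontents

\section{Introduction and the main results}

\subsection{The setting and the classical result}

Let $\Omega\subset\R^2$ be a bounded, connected domain with $C^\infty$ boundary. We study the Dirichlet realization of
\begin{equation}\label{eq:op}
L_h=(-ih\nabla-\A)^2=(-ih\partial_x-y)^2-h^2\partial_y^2\qquad\text{in } L^2(\Omega),
\end{equation}
where $\A(x,y)=(y,0)$ and $h>0$. Every non-zero constant magnetic field in the plane reduces to this one by a dilation, a change of gauge and, if necessary, complex conjugation. A classical particle of energy $E$ runs counterclockwise along circles of radius $\sqrt E$, the Larmor circles, and is reflected specularly by $\partial\Omega$. This is the magnetic billiard of \cite{RoBe,BeKu}.

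Let $N(E,L_h)$ be the number of eigenvalues of $L_h$ below $E$, with multiplicities. The two-term Weyl law at the energy $E>0$ is the statement
\begin{equation}\label{eq:weyl}
N(E,L_h)=\frac{|\Omega|\,E}{4\pi h^2}-\frac{|\partial\Omega|\sqrt E}{4\pi h}+o(h^{-1})\qquad\text{as } h\to0 .
\end{equation}
Ivrii's method proves such a formula when the periodic billiard trajectories of energy $E$ form a null set \cite{Iv1,Iv2,Iv3}. Without a magnetic field, Ivrii conjectured that this hypothesis always holds. In the plane this was shown for period three by Rychlik \cite{Ry} and for period four by Glutsyuk and Kudryashov \cite{GlKu}. A proof for all periods is presented in the recent preprint \cite{Pl}. The corresponding statement is known to fail on the sphere (see \cite{BKNZ}) and for projective billiards (see Fierobe's section of \cite{Open}, and \cite{Go}).

In a constant field there is one obvious source of periodic trajectories, namely the Larmor circles that fit inside $\Omega$. They produce the Landau levels $(2k-1)h$, $k=1,2,\ldots$. The magnetic version of Ivrii's conjecture therefore concerns the remaining trajectories:
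\begin{quote}
\emph{Do the periodic trajectories that hit $\partial\Omega$ always form a null set? In particular, does \eqref{eq:weyl} hold whenever $\overline\Omega$ contains no Larmor circle of energy $E$?}
\end{quote}
We have found no previous answer to either question. We prove that both answers are negative.

\begin{theorem}\label{thm:classical}
For every integer $m\geq2$ there are a bounded, connected domain $\Omega\subset\R^2$ with $C^\infty$ boundary and a number $\delta>0$ such that the following holds for all $E\in[1-\delta,1+\delta]$.
\begin{enumerate}
\item[(i)] The set $\overline\Omega$ contains no circle of radius $\sqrt E$.
\item[(ii)] There is a non-empty open set of initial positions and directions whose trajectories of energy $E$ are periodic. They have exactly $2m$ reflections per minimal period, all of them transversal.
\end{enumerate}
For $m=2$ the domain can be chosen doubly connected.
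\end{theorem}

Thus the conjecture fails already for period four, where its Euclidean version is a theorem. The domains have flat boundary pieces at the points of reflection. Parallel straight mirrors act on the center of the Larmor circle by commuting maps, and the two sides of one line act by mutually inverse maps. We arrange the mirrors so that a trajectory realizes a commutator.

Two earlier observations are close to this mechanism. The inverse relation between reflections from the two sides of a curve underlies the interior--exterior duality of Hornberger and Smilansky \cite{HoSm}. Glutsyuk remarks in \cite{Open} that commuting Euclidean reflections would contradict Ivrii's conjecture if inverses of reflections were allowed. What is new here is that, in a magnetic field, all the factors of a commutator can be actual reflections along one trajectory in a smooth domain.

The hole cannot be avoided as long as the mirrors are parallel.

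\begin{proposition}\label{prop:hole}
Let $\Omega$ be smooth, bounded and simply connected, and fix $E>0$ and a direction. Consider the periodic trajectories of energy $E$ which hit $\partial\Omega$, and whose reflections are all transversal and occur at interior points of straight segments of $\partial\Omega$ parallel to that direction. Their initial data form a null set.
\end{proposition}

We do not decide the magnetic conjecture for general simply connected domains, in particular for convex ones, nor for odd periods.

\subsection{The spectral consequences}

The periodic trajectories of Theorem \ref{thm:classical} give rise to extremely narrow clusters of eigenvalues.

\begin{theorem}\label{thm:quantum}
Let $\Omega$ be the doubly connected domain constructed for Theorem \ref{thm:classical}. There are $\delta,c_0>0$, and for every $M\geq1$ a number $h_M>0$, with the following property. If $0<h\leq h_M$ and $n$ is an integer with $|nh-1|\leq\delta$, then $L_h$ has at least $c_0/h$ eigenvalues, counted with multiplicity, in
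$$
[\,nh-h^M,\ nh+h^M\,].
$$
\end{theorem}

For odd $n$ the point $nh$ is a Landau level, although no Larmor circle of that energy fits into the domain. For even $n$ it lies in the middle of a Landau gap. The size $1/h$ of the clusters is the largest allowed by the general $O(h^{-1})$ bound on the Weyl remainder \cite{Iv2}. By a dilation, the theorem also describes large samples in a fixed field. The Dirichlet operator $(-i\nabla-\A)^2$ in $R\,\Omega$ has at least $c_0R^2$ eigenvalues within $O(R^{-\infty})$ of every integer $n$ with $|n-R^2|\leq\delta R^2$.

That periodic sets of positive measure can cause clustering is well known; see \cite{SaVa,PePo}. We do not use this theory. We construct the quasimodes directly, which gives both the exact position of the clusters and their $O(h^\infty)$ width.

\begin{corollary}\label{cor:weyl}
Let $\Omega$ and $\delta$ be as in Theorem \ref{thm:quantum}. For all but countably many $E\in(1-\delta,1+\delta)$, the quantity
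$$
R_h(E):=h\left(N(E,L_h)-\frac{|\Omega|\,E}{4\pi h^2}\right)
$$
has no finite limit as $h\to0$. In particular \eqref{eq:weyl} fails at these energies, and it cannot be repaired by changing the second coefficient.
\end{corollary}

After a dilation one obtains, for any prescribed constant field $B\neq0$ and any prescribed energy $E>0$, a smooth domain without Larmor circles in which the two-term law fails.

\subsection{Outline of the paper}

The quasimodes are superpositions of oscillator coherent states along a classical path, a standard device (see, e.g., \cite{PaUr}). The specific feature of our construction is that the four reflection conditions can be solved exactly, by the same commutation as in the classical problem.

\begin{itemize}
\item Section \ref{sec:classical} constructs the domains and proves Theorem \ref{thm:classical} and Proposition \ref{prop:hole}.
\item Section \ref{sec:plane} introduces approximate solutions on the whole plane that live near an arc of a Larmor circle.
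\item Section \ref{sec:quantum} joins four such solutions and proves Theorem \ref{thm:quantum}.
\item Section \ref{sec:cor} derives Corollary \ref{cor:weyl}.
\item Appendix \ref{app} contains the two facts about the harmonic oscillator that we need.
\end{itemize}

\section{Trajectories between parallel mirrors}\label{sec:classical}

\subsection{Reflection in a horizontal line}

We write $r=\sqrt E$ and parametrize the Larmor circle with center $(X,\xi)$ by
$$
t\longmapsto(X+r\cos t,\ \xi+r\sin t).
$$
If $|\ell-\xi|<r$, the circle crosses the line $y=\ell$ upwards at $x=X+w_\ell$ and downwards at $x=X-w_\ell$, where
\begin{equation}\label{eq:w}
w_\ell=w_\ell(\xi,r):=\sqrt{r^2-(\ell-\xi)^2}.
\end{equation}
We call a piece of this line a \emph{ceiling} if the particle hits it from below, and a \emph{floor} if the particle hits it from above.

\begin{lemma}\label{lem:reflection}
A reflection in the line $y=\ell$ preserves $\xi$ and $r$. It replaces $X$ by $X+2w_\ell$ at a ceiling and by $X-2w_\ell$ at a floor.
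\end{lemma}

\begin{proof}
The direction of motion is $(-\sin t,\cos t)$, so the reflection replaces $t$ by $\pi-t$ and keeps the speed. Since the position does not change, the new center is $(X+2r\cos t,\xi)$. Finally, $r\cos t=w_\ell$ at a ceiling and $r\cos t=-w_\ell$ at a floor.
\end{proof}

\subsection{The reference curve and the domain}

Fix $m\geq2$ and define the heights
$$
\ell_j=\ell_{m+j}:=\sqrt{1-4^{1-j}},\qquad 1\leq j\leq m .
$$
They are chosen so that $w_{\ell_j}(0,1)=2^{1-j}$. For $(X,\xi,r)$ close to $(0,0,1)$ put $X_0:=X$ and
\begin{equation}\label{eq:centers}
X_j:=X_{j-1}+2w_{\ell_j},\qquad X_{m+j}:=X_{m+j-1}-2w_{\ell_j},\qquad 1\leq j\leq m .
\end{equation}
Every term is added once and subtracted once, so
\begin{equation}\label{eq:closure}
X_{2m}=X_0\qquad\text{identically in } (X,\xi,r).
\end{equation}
We take indices modulo $2m$. The circles of radius $r$ about $(X_{j-1},\xi)$ and $(X_j,\xi)$ both pass through the vertex
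$$
P_j:=\left(\tfrac12(X_{j-1}+X_j),\ \ell_j\right).
$$
Let $\gamma_j$ be the counterclockwise arc from $P_j$ to $P_{j+1}$ on the circle about $(X_j,\xi)$. Since $\ell_j\neq\ell_{j+1}$, it is a proper arc. The arcs form a closed curve $\Gamma(X,\xi,r)$. By Lemma \ref{lem:reflection}, this curve obeys the reflection law for ceilings at $P_1,\ldots,P_m$ and floors at $P_{m+1},\ldots,P_{2m}$.

From now on $X_j$, $P_j$ and $\gamma_j$ refer to the \emph{reference curve} $\Gamma:=\Gamma(0,0,1)$.

\begin{lemma}\label{lem:curve}
Each vertex $P_j$ lies on $\gamma_{j-1}$ and $\gamma_j$ and on no other arc. The curve $\Gamma$ contains no circle of radius one. If $m=2$, then $\Gamma$ is a Jordan curve.
\end{lemma}

\begin{proof}
We have $2=X_1<\dots<X_m$ and $2>X_{m+1}>\dots>X_{2m}=0$. Hence the $2m$ arcs lie on distinct circles. Only two unit circles centered on the $x$-axis pass through $P_j$, which gives the first claim. A unit circle contains at most one of the arcs, which is proper, and meets the others in finitely many points. This gives the second claim.

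For $m=2$ the curve is described by the following table, in which $\gamma_j$ corresponds to $t\in[t_j^-,t_j^+]$.
\begin{equation}\label{eq:table}
\begin{array}{c|cccc}
j&0&1&2&3\\ \hline
X_j&0&2&3&1\\
P_j&(\frac12,\frac{\sqrt3}2)&(1,0)&(\frac52,\frac{\sqrt3}2)&(2,0)\\[2pt]
t_j^-&\pi/3&\pi&2\pi/3&0\\
t_j^+&2\pi&7\pi/3&\pi&2\pi/3
\end{array}
\end{equation}
Apart from the vertices, the four circles intersect at $(\frac32,\frac{\sqrt3}2)$ and at three points with $y=-\frac{\sqrt3}2$. The first point lies on the circles of $\gamma_1$ and $\gamma_3$, but not on $\gamma_1$. Each of the other three involves the circle of $\gamma_2$ or of $\gamma_3$, and these two arcs lie in $\{y\geq0\}$.
\end{proof}

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=1.6]
\fill[gray] (0.85,0) rectangle (1.15,0.07);
\fill[gray] (2.35,0.866) rectangle (2.65,0.936);
\fill[gray] (1.85,-0.07) rectangle (2.15,0);
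\fill[gray] (0.35,0.796) rectangle (0.65,0.866);
\draw[thick] (0.5,0.866) arc (60:360:1);
\draw[thick] (1,0) arc (180:420:1);
\draw[thick] (2.5,0.866) arc (120:180:1);
\draw[thick] (2,0) arc (0:120:1);
\node at (1,0.22) {$P_1$};
\node at (2.5,1.09) {$P_2$};
\node at (2,-0.23) {$P_3$};
\node at (0.5,0.63) {$P_0$};
\node at (-1.2,0) {$\gamma_0$};
\node at (3.2,0) {$\gamma_1$};
\node at (2.3,0.4) {$\gamma_2$};
\node at (1.3,1.12) {$\gamma_3$};
\end{tikzpicture}
\caption{The reference curve for $m=2$, with its two ceilings and two floors.}
\end{figure}

We say that a smooth, bounded, connected domain $\Omega$ is \emph{adapted} to $\Gamma$ if it has two properties:
\begin{enumerate}
\item[(a)] every point of $\Gamma$ other than a vertex belongs to $\Omega$;
\item[(b)] near $P_j$, the domain coincides with $\{y<\ell_j\}$ for $1\leq j\leq m$, and with $\{y>\ell_j\}$ for $m<j\leq2m$.
\end{enumerate}

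\begin{lemma}\label{lem:domain}
Every neighborhood of $\Gamma$ contains an adapted domain. If $m=2$, it contains a doubly connected one.
\end{lemma}

\begin{proof}
Inside the given neighborhood choose a smooth, bounded, connected domain $V\supset\Gamma$. By Lemma \ref{lem:curve}, near $P_j$ the curve consists only of the ends of $\gamma_{j-1}$ and $\gamma_j$. Both lie on one side of the line $y=\ell_j$. On the other side place a small, smooth, compact convex obstacle $K_j\subset V$, whose boundary contains a segment of this line centered at $P_j$. If the obstacles are small enough, they are disjoint and $K_j\cap\Gamma=\{P_j\}$. Then $\Omega=V\setminus\bigcup_jK_j$ is adapted.

Each component of $\R^2\setminus\Omega$, with the vertices removed, lies in a single component of $\R^2\setminus\Gamma$. Suppose that two of them lie in the same one. Then there is a simple arc in $\Omega\setminus\Gamma$ joining two different components of $\partial\Omega$, with endpoints different from the vertices. Remove a thin neighborhood of this arc from $\Omega$ and round off the corners. The result is adapted and has one boundary component fewer. We repeat this as long as possible.

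For $m=2$, the set $\R^2\setminus\Gamma$ has two components. The bounded one contains the interior of $K_1$, so the final domain has exactly one hole.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:classical} and Proposition \ref{prop:hole}}

\begin{proof}[Proof of Theorem \ref{thm:classical}]
By Lemma \ref{lem:curve} and compactness, $\Gamma$ has a closed neighborhood that contains no circle with radius in some interval around $1$. Take $\Omega$ inside this neighborhood as in Lemma \ref{lem:domain}. This gives (i).

Let $(X,\xi,r)$ be close to $(0,0,1)$. The vertices of $\Gamma(X,\xi,r)$ lie on the same horizontal lines as those of $\Gamma$, and close to them. By (b) they belong to $\partial\Omega$. The arcs are $C^1$-close to the reference arcs. Near the vertices they are transversal to the mirrors and lie on the side of $\Omega$. Away from the vertices they lie in $\Omega$ by (a). Hence $\Gamma(X,\xi,r)$ is a billiard trajectory in $\Omega$, and it is periodic by \eqref{eq:closure}. Its $2m$ centers are distinct, so its minimal period contains $2m$ reflections.

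For fixed $r$, the variables $(X,\xi,t)$ are local coordinates on the space of positions and directions. Letting $t$ vary in a small interval inside the arc $\gamma_0$, we obtain the open set in (ii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:hole}]
We may assume that the direction is horizontal. Consider a trajectory as in the statement, and let $\ell_-$ and $\ell_+$ be the lowest and the highest of the heights at which it is reflected.

\emph{Step 1. There is no reflection at a ceiling of height $\ell_-$.}
Suppose there is one, at a point $P$, and choose $P'\notin\overline\Omega$ slightly above $P$. The part of the trajectory in $\{y<\ell_-\}$ consists of free circular arcs. Each runs from a point of the line $y=\ell_-$ to a point further to the right. Replace each arc by its chord. This does not change the winding number about $P'$.

The new curve meets the downward vertical ray from $P'$ only at $P$. It does so at least once, and always from left to right, because $\overline\Omega\subset\{y\leq\ell_-\}$ near $P$. The winding number is therefore positive. This is impossible for a closed curve in the simply connected set $\overline\Omega$.

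\emph{Step 2. The possible values of $\xi$ are countable.}
Let $k_\ell$ be the number of reflections at ceilings of height $\ell$ in one period, minus the number at floors of that height. Step 1 gives $k_{\ell_-}<0$. By Lemma \ref{lem:reflection}, periodicity implies
$$
\sum_\ell k_\ell\,w_\ell(\xi,r)=0 .
$$
The left side is an analytic function of $\xi\in(\ell_+-r,\ell_-+r)$. It does not vanish identically: as $\xi\nearrow\ell_-+r$, the derivative of $w_{\ell_-}$ is unbounded, while the other derivatives stay bounded. Hence it has at most countably many zeros. The horizontal segments of $\partial\Omega$ have only countably many heights, so there are only countably many such equations. Thus $\xi$ belongs to a fixed countable set, and the initial data form a null set.
\end{proof}

\section{Approximate solutions on the whole plane}\label{sec:plane}

In this section $L_h$ denotes the differential expression \eqref{eq:op} on $\R^2$, and $r\in[1/2,2]$. We use the oscillator coherent states
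\begin{equation}\label{eq:g}
\begin{aligned}
g(t,Y)&:=\exp\left(\frac ih\,\varphi(t,Y)-\frac{it}2\right),\\
\varphi(t,Y)&:=r^2\left(\frac t2+\frac{\sin2t}4\right)+r\cos t\,(Y-r\sin t)+\frac i2(Y-r\sin t)^2 .
\end{aligned}
\end{equation}
Note that $\im\varphi\geq0$, so $|g|\leq1$.

Let $a\in C_0^\infty(\R)$ be fixed. Let $F$ be a smooth real function on a fixed compact interval, and let $b$ be smooth and supported in that interval. The functions $F$ and $b$ may depend on $h$ and on other parameters, but we assume uniform bounds on each of their derivatives. Put
\begin{equation}\label{eq:packet}
u[a](x,y):=\iint e^{i(x\xi-F(\xi))/h}\,b(\xi)\,a(t)\,g(t,y-\xi)\,dt\,d\xi .
\end{equation}
The next proposition says that $u[a]$ lives on a family of Larmor arcs, and that it solves the equation except where $a$ varies.

\begin{proposition}\label{prop:packet}
One has $(L_h-r^2)\,u[a]=-2ih\,u[a']$. Moreover, let
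$$
Z:=\left\{\left(F'(\xi)+r\cos t,\ \xi+r\sin t\right):\ \xi\in\supp b,\ t\in\supp a\right\}.
$$
For every $d>0$, every $M\geq0$ and every multi-index $\alpha$, there is a constant $C$ such that, for $0<h\leq1$,
\begin{equation}\label{eq:localization}
|\partial^\alpha u[a](x,y)|\leq C\,h^M(1+|x|+|y|)^{-M}\qquad\text{if }\dist((x,y),Z)\geq d .
\end{equation}
\end{proposition}

\begin{proof}
On functions of the form $e^{ix\xi/h}w(y-\xi)$, the operator $L_h$ acts on $w$ as $-h^2\partial_Y^2+Y^2$. The first claim therefore follows from \eqref{eq:osc} and an integration by parts in $t$.

The total phase $\Phi=x\xi-F(\xi)+\varphi(t,y-\xi)$ has non-negative imaginary part, and
$$
\partial_\xi\Phi=\left(x-F'(\xi)-r\cos t\right)-i\left(y-\xi-r\sin t\right).
$$
On the support of the integrand, $|\partial_\xi\Phi|\geq\dist((x,y),Z)$. In the region of \eqref{eq:localization} this is at least $c\,(1+|x|+|y|)$, since $Z$ is bounded. The higher $\xi$-derivatives of $\Phi$ are bounded independently of $(x,y)$. Each integration by parts in $\xi$ thus gains a factor $Ch(1+|x|+|y|)^{-1}$. Each derivative in $x$ or $y$ costs at most a factor $Ch^{-1}(1+|y|)$. Integrating by parts often enough gives \eqref{eq:localization}.
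\end{proof}

\section{Proof of Theorem \ref{thm:quantum}}\label{sec:quantum}

Let $m=2$, and let $\Omega$ be any domain adapted to $\Gamma$. We use the data in \eqref{eq:table}, with indices modulo $4$, and we write $z_j(t):=(X_j+\cos t,\sin t)$. Throughout,
$$
r^2=E=nh,\qquad |E-1|\leq\delta ,
$$
where $n$ is an integer. The small number $\delta$ will be fixed independently of $h$ and $n$. All estimates are uniform in $n$, and $c,C$ denote positive constants.

\subsection{Cut-offs and amplitudes}

Fix $\eps\in(0,1/20)$ so small that $\Omega$ coincides with the half-plane from (b) in the open disk $D_j$ of radius $3\eps$ about each vertex $P_j$. Choose $\rho\in C_0^\infty(-2\eps,2\eps)$ with $\rho=1$ on $[-\eps,\eps]$, and put $\rho_j^\pm:=\rho(\cdot-t_j^\pm)$.

Let $\rho_j$ be equal to $1$ on $[t_j^-,t_j^+]$, to $\rho_j^-$ on the left of this interval, and to $\rho_j^+$ on its right. Then $\rho_j$ is smooth, and
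\begin{equation}\label{eq:split}
\rho_j=\rho_j^-+\rho_j^0+\rho_j^+,\qquad\supp\rho_j^0\subset[t_j^-+\eps,\,t_j^+-\eps].
\end{equation}
An arc continued beyond one of its endpoints passes through the mirror. Together with (a), this gives
\begin{equation}\label{eq:supports}
z_j(\supp\rho_j')\cap\overline\Omega=\emptyset,\qquad z_j(\supp\rho_j^0)\subset\Omega .
\end{equation}

For $\tau$ with $|\cos\tau|\geq1/2$ define
\begin{equation}\label{eq:G}
G_\tau(\xi):=\int\rho(t-\tau)\,g(t,\sin\tau-\xi)\,dt .
\end{equation}
This is the trace, on the line $y=\sin\tau$, of the wave that crosses it at the angle $t=\tau$. Since $r^2=nh$, formula \eqref{eq:period} gives
\begin{equation}\label{eq:omega}
G_{\tau+2\pi}=\omega\,G_\tau,\qquad\omega:=(-1)^{n+1}.
\end{equation}
To the four arcs we attach the amplitudes
\begin{equation}\label{eq:amplitudes}
Q_0:=G_\pi G_{2\pi/3},\qquad Q_1:=-\omega\,G_0G_{2\pi/3},\qquad Q_2:=G_0G_{\pi/3},\qquad Q_3:=-G_\pi G_{\pi/3}.
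\end{equation}
The following exact identities are the quantum counterpart of \eqref{eq:closure}.

\begin{lemma}\label{lem:matching}
For every $j$ one has $Q_j\,G_{t_j^+}+Q_{j+1}\,G_{t_{j+1}^-}=0$.
\end{lemma}

\begin{proof}
By \eqref{eq:table} and \eqref{eq:omega}, the four expressions are
\begin{align*}
\omega Q_0G_0+Q_1G_\pi&=(\omega-\omega)\,G_0G_\pi G_{2\pi/3},\\
\omega Q_1G_{\pi/3}+Q_2G_{2\pi/3}&=(1-\omega^2)\,G_0G_{\pi/3}G_{2\pi/3},\\
Q_2G_\pi+Q_3G_0&=(1-1)\,G_0G_\pi G_{\pi/3},\\
Q_3G_{2\pi/3}+Q_0G_{\pi/3}&=(1-1)\,G_\pi G_{\pi/3}G_{2\pi/3}.
\end{align*}
They all vanish because $\omega^2=1$.
\end{proof}

The condition $\omega^2=1$ is the only place where we use that $E/h$ is an integer. It does not involve $\xi$, and this is why many states share the same energy.

\subsection{The trial functions}

Choose $\chi\in C_0^\infty(-2\delta,2\delta)$ with $\chi=1$ on $[-\delta,\delta]$. For a vector $\bc=(\bc_k)$, indexed by the integers $k$ with $|k|\leq\delta^2/(\pi h)$, put
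$$
f(\xi):=\chi(\xi)\,e^{-3i\xi/(2h)}\sum_k\bc_k\,e^{-i\pi k\xi/\delta}.
$$
These vectors form a space of dimension at least $\delta^2/(\pi h)$. We denote their Euclidean norm by $|\bc|$. Orthogonality of the exponentials on intervals of length $2\delta$ gives
\begin{equation}\label{eq:fnorm}
2\delta\,|\bc|^2\leq\|f\|_{L^2(\R)}^2\leq C\,|\bc|^2 .
\end{equation}
For a cut-off function $a$ we define
$$
v_j[a](x,y):=\iint e^{ix\xi/h}f(\xi)\,Q_j(\xi)\,a(t)\,g(t,y-\xi)\,dt\,d\xi,
\qquad\text{and we put}\qquad v:=\sum_{j=0}^3v_j[\rho_j].
$$
We call such a function \emph{negligible} on a set $S$ if, for every $M$, each of its derivatives is bounded on $S$ by $C\,h^M(1+|x|+|y|)^{-M}|\bc|$.

\begin{lemma}\label{lem:negligible}
Let $a\in C_0^\infty(\R)$, and let $S\subset\R^2$ be a closed set disjoint from $z_j(\supp a)$. If $\delta$ is small enough, then $v_j[a]$ is negligible on $S$.
\end{lemma}

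\begin{proof}
Since $\sum_k|\bc_k|\leq Ch^{-1/2}|\bc|$, it is enough to consider a single term of $f$. Such a term is $\chi(\xi)e^{-iX\xi/h}$ with $X=\frac32+\pi hk/\delta$, so that $|X-\frac32|\leq\delta$.

By Lemma \ref{lem:stationary}, its product with $Q_j$ equals $h\,e^{-iF_j/h}\,b_j$, with $F_j$ and $b_j$ as in Section \ref{sec:plane}. Writing $w=w_0(\xi,r)$ and $\widetilde w=w_{\sqrt3/2}(\xi,r)$, the same lemma gives
$$
F_0'=X-w-\widetilde w,\qquad F_1'=X+w-\widetilde w,\qquad F_2'=X+w+\widetilde w,\qquad F_3'=X-w+\widetilde w .
$$
On $\supp\chi$ we have $w=1+O(\delta)$ and $\widetilde w=\frac12+O(\delta)$. Hence $F_j'=X_j+O(\delta)$ in all four cases.

The set $Z$ in Proposition \ref{prop:packet} therefore lies within distance $O(\delta)$ of the compact set $z_j(\supp a)$. For small $\delta$ it stays at a fixed positive distance from $S$, and \eqref{eq:localization} applies.
\end{proof}

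We will use this lemma only for finitely many triples $(j,a,S)$, none of which depends on $\delta$. We fix one $\delta$ that works for all of them and for Lemma \ref{lem:stationary}.

\subsection{Completing the proof}

\emph{Step 1. The equation.}
By Proposition \ref{prop:packet},
$$
(L_h-E)\,v=-2ih\sum_jv_j[\rho_j'] .
$$
The first relation in \eqref{eq:supports} and Lemma \ref{lem:negligible} show that the right side is negligible on $\overline\Omega$.

\medskip
\emph{Step 2. The boundary values.}
Using \eqref{eq:split}, we group the terms of $v$ as
$$
v=\sum_jv_j[\rho_j^0]+\sum_j\left(v_j[\rho_j^+]+v_{j+1}[\rho_{j+1}^-]\right).
$$
The first sum is negligible on $\partial\Omega$, by the second relation in \eqref{eq:supports}.

Consider the $j$-th term of the second sum. The two arcs associated with it lie within distance $2\eps$ of $P_{j+1}$. The term is therefore negligible on $\partial\Omega\setminus D_{j+1}$. The remaining part of $\partial\Omega$ lies on the line
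$$
y=\ell_{j+1}=\sin t_j^+=\sin t_{j+1}^- .
$$
On this line, by \eqref{eq:G}, the term equals
$$
\int e^{ix\xi/h}f(\xi)\left(Q_j\,G_{t_j^+}+Q_{j+1}\,G_{t_{j+1}^-}\right)(\xi)\,d\xi ,
$$
which vanishes identically by Lemma \ref{lem:matching}. We conclude that
\begin{equation}\label{eq:boundary}
\|v\|_{C^2(\partial\Omega)}\leq C_M\,h^M\,|\bc|\qquad\text{for every } M .
\end{equation}

\medskip
\emph{Step 3. A lower bound on the norm.}
The point $z_0(\pi)=(-1,0)$ belongs to $\Omega$. Choose $\kappa\in(0,1/2)$, depending only on $\Omega$, such that
$$
\mathcal R:=[-1-\kappa,-1+\kappa]\times[0,\kappa]\subset\Omega ,
$$
and let $J$ be the lower side of this rectangle. Put $\rho_*:=\rho(\cdot-\pi)$ and $v_*:=v_0[\rho_*]$.

The circles $z_1,z_2,z_3$ lie in $\{x\geq0\}$. The set $z_0(\supp(\rho_0-\rho_*))$ meets the $x$-axis only at $(1,0)$. Hence $v-v_*$ is negligible on $J$. The set $z_0(\supp\rho_*)$ meets the $x$-axis only at $(-1,0)$, so $v_*$ is negligible on the part of the axis outside $J$.

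On the whole axis,
$$
v_*(x,0)=\int e^{ix\xi/h}f(\xi)\,Q_0(\xi)\,G_\pi(\xi)\,d\xi .
$$
Lemma \ref{lem:stationary} gives $|Q_0G_\pi|\geq c\,h^{3/2}$ on $\supp\chi$. By Plancherel's theorem and \eqref{eq:fnorm}, the $L^2(\R)$ norm of $v_*(\cdot,0)$ is at least $c\,h^2|\bc|$. For small $h$ it follows that
\begin{equation}\label{eq:traceJ}
\|v\|_{L^2(J)}\geq c\,h^2|\bc| .
\end{equation}

On the other hand, $|Q_j|\leq Ch$ on $\supp\chi$, and one derivative in $x$ or $y$ costs a factor $C/h$. With \eqref{eq:fnorm} this gives $\|v\|_{H^1(\mathcal R)}\leq C|\bc|$. We combine this bound and \eqref{eq:traceJ} with the trace inequality
$$
\|v\|_{L^2(J)}^2\leq C\,\|v\|_{L^2(\mathcal R)}\|v\|_{H^1(\mathcal R)}
$$
and obtain
\begin{equation}\label{eq:lower}
\|v\|_{L^2(\Omega)}\geq c\,h^4|\bc| .
\end{equation}

\medskip
\emph{Step 4. Counting.}
Let $\mathcal E:C^2(\partial\Omega)\to C^2(\overline\Omega)$ be a fixed bounded linear extension operator, and put
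$$
u:=v-\mathcal E(v|_{\partial\Omega}).
$$
This function depends linearly on $\bc$ and lies in the domain $H^2(\Omega)\cap H_0^1(\Omega)$ of $L_h$. By Step 1, \eqref{eq:boundary} and \eqref{eq:lower}, for small $h$,
$$
\|u\|\geq c\,h^4|\bc|,\qquad\|(L_h-E)u\|\leq C_M\,h^{M+5}|\bc| .
$$
The functions $u$ thus form a space of dimension at least $\delta^2/(\pi h)$. For $h\leq h_M$, every element of this space satisfies
$$
\|(L_h-E)u\|\leq\tfrac12h^M\|u\| .
$$
By the spectral theorem, no non-zero element is orthogonal to all eigenfunctions with eigenvalues in $[E-h^M,E+h^M]$. This interval therefore contains at least $\delta^2/(\pi h)$ eigenvalues. Theorem \ref{thm:quantum} follows with $c_0=\delta^2/\pi$.
\qed

\section{Proof of Corollary \ref{cor:weyl}}\label{sec:cor}

For $q\in\mathbb Q$ and $k\in\mathbb N$ let
$$
S_{q,k}:=\left\{E\in(1-\delta,1+\delta):\ |R_h(E)-q|\leq c_0/4\ \text{ for all } 0<h\leq1/k\right\}.
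$$
If $R_h(E)$ has a finite limit, then $E$ belongs to one of these countably many sets. It suffices to show that each of them is finite.

Suppose that $S_{q,k}$ is infinite. Then it contains pairs $E_1<E_2$ for which $s:=E_2-E_1$ is arbitrarily small. Put
$$
E:=\frac{E_1+E_2}2,\qquad\eta:=\frac{\pi c_0}{2|\Omega|},\qquad n:=\left\lceil\frac{\eta E}s\right\rceil,\qquad h:=\frac En .
$$
For small $s$ we have $s/(2\eta)\leq h\leq s/\eta$. In particular, we may assume that $h\leq\min\{1/k,h_2\}$ and $h^2<s/2$.

By Theorem \ref{thm:quantum} with $M=2$, there are at least $c_0/h$ eigenvalues in $[E-h^2,E+h^2]\subset(E_1,E_2)$. Hence
$$
c_0\leq h\left(N(E_2,L_h)-N(E_1,L_h)\right)=R_h(E_2)-R_h(E_1)+\frac{|\Omega|\,s}{4\pi h}\leq\frac{c_0}2+\frac{|\Omega|\,\eta}{2\pi}=\frac{3c_0}4 .
$$
This contradiction proves the corollary.
\qed

\appendix

\section{Coherent states of the one-dimensional oscillator}\label{app}

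The functions $g$ and $\varphi$ are defined in \eqref{eq:g}.

\begin{lemma}\label{lem:osc}
For all $t,Y\in\R$,
\begin{align}
\left(-h^2\partial_Y^2+Y^2-r^2\right)g(t,Y)&=2ih\,\partial_tg(t,Y),\label{eq:osc}\\
g(t+2\pi,Y)&=-e^{i\pi r^2/h}\,g(t,Y).\label{eq:period}
\end{align}
\end{lemma}

\begin{proof}
With $\zeta:=Y-r\sin t$ we have
\begin{equation}\label{eq:derivatives}
\partial_Y\varphi=r\cos t+i\zeta,\qquad\partial_Y^2\varphi=i,\qquad\partial_t\varphi=-ire^{-it}\zeta .
\end{equation}
Using these formulas, one finds that both sides of \eqref{eq:osc} equal $(h+2ire^{-it}\zeta)\,g$. Formula \eqref{eq:period} follows from $\varphi(t+2\pi,Y)=\varphi(t,Y)+\pi r^2$.
\end{proof}

\begin{lemma}\label{lem:stationary}
Fix $\tau$ with $|\cos\tau|\geq1/2$, let $\ell=\sin\tau$, and let $G_\tau$ be given by \eqref{eq:G}. If $|\xi|$, $|r-1|$ and $h$ are sufficiently small, then
$$
G_\tau(\xi)=h^{1/2}\,e^{i\sigma(\xi)/h}\,\mu(\xi),\qquad\sigma'(\xi)=-\operatorname{sgn}(\cos\tau)\,w_\ell(\xi,r).
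$$
Here $\sigma$ is real and $|\mu|\geq c>0$. The functions $\sigma$ and $\mu$, and each of their derivatives in $\xi$, are bounded uniformly in $h$ and $r$.
\end{lemma}

\begin{proof}
Let $\theta=\theta(\xi)$ be the solution of $r\sin\theta=\ell-\xi$ with $|\theta-\tau|<\eps/2$. It depends smoothly on $(\xi,r)$. Put $\sigma(\xi):=\varphi(\theta,\ell-\xi)$. At this point $\zeta=0$, so $\sigma$ is real. By \eqref{eq:derivatives}, $\partial_t\varphi$ vanishes there, and therefore $\sigma'=-r\cos\theta$, as claimed.

Now set
$$
\psi(s,\xi):=\varphi(\theta+s,\ell-\xi)-\sigma(\xi).
$$
For every $\xi$ we have $\psi=\partial_s\psi=0$ at $s=0$. Hence $\partial_\xi^k\psi=O(s^2)$ for each $k\geq0$. Since $|\cos t|\geq2/5$ for $|t-\tau|\leq2\eps$, we also have
$$
\im\psi=\tfrac12r^2\left(\sin(\theta+s)-\sin\theta\right)^2\geq c\,s^2
$$
whenever $|\theta+s-\tau|\leq2\eps$.

The substitution $t=\theta+h^{1/2}s$ in \eqref{eq:G} gives the stated representation with
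$$
\mu(\xi)=\int\rho\left(\theta-\tau+h^{1/2}s\right)e^{-i(\theta+h^{1/2}s)/2}\,e^{i\psi(h^{1/2}s,\xi)/h}\,ds .
$$
The $k$-th $\xi$-derivative of the integrand is bounded by $C_k(1+s^2)^ke^{-cs^2}$. This proves the bounds on $\mu$ and its derivatives.

Finally, let $\beta:=\partial_s^2\psi(0,\xi)=ir^2e^{-i\theta}\cos\theta$, and note that $\im\beta=r^2\cos^2\theta>0$. As $h\to0$,
$$
\mu(\xi)\longrightarrow e^{-i\theta/2}\int e^{i\beta s^2/2}\,ds ,
$$
uniformly in $\xi$ and $r$. The limit has modulus $(2\pi/|\beta|)^{1/2}$, which gives the lower bound on $|\mu|$.
\end{proof}

\end{document}
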